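\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{facts}[theorem]{Facts}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Lipman's conjectures on adjoints of ideals\\ in regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

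\begin{document}
\maketitle

\begin{abstract}
Let $D$ be an excellent regular local ring. Lipman conjectured in 1994 that $\adj(I^{n+1})=I\adj(I^n)$ whenever $n+1$ is at least the analytic spread of $I$. We prove that the conjecture holds for $D$ if and only if $\dim D\le 3$ or $D$ contains $\mathbb Q$. In all the remaining rings, the equality fails for arbitrarily large $n$ and Lipman's vanishing conjecture is false. Subadditivity of adjoints fails in those of prime characteristic.
\end{abstract}

\section{Introduction}

Let $D$ be a regular local ring with maximal ideal $\m$. For $\dim D=2$, Heinzer and Olberding \cite{HO} describe the Noetherian rings obtained by intersecting local rings on nonsingular projective models over $D$. Their results hold in every characteristic, as do the two theories on which they rest: Zariski's theory of complete ideals and Lipman's theory of rational singularities \cite{L69}. We ask how much of this foundation remains in higher dimension.

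Lipman \cite{L94} gave this question a precise form by means of another intersection of the same kind. Let $I$ be a nonzero ideal of $D$, and let $Y$ be a nonsingular projective model over $D$ on which $I$ is invertible. The \emph{adjoint} $\adj(I)$ is the intersection of the fractional ideals $IJ_{S/D}^{-1}$, where $S$ runs through the local rings on $Y$ and $J_{S/D}$ is the Jacobian ideal. Equivalently, $\adj(I)=H^0(Y,I\omega_Y)$. It can be defined without reference to $Y$, and over $\mathbb C$ it is the multiplier ideal of $I$. Writing $\ell(I)$ for the analytic spread, Lipman's conjectures \cite[(1.6) and (2.2)]{L94} are:
\begin{enumerate}
\item[(A)] $\adj(I^{n+1})=I\adj(I^n)$ for all $n\ge \ell(I)-1$.
\item[(B)] $H^i(Y,I\omega_Y)=0$ for all $i>0$, where $Y$ is obtained from $\Spec D$ by blowing up nonsingular centers and $I\OO_Y$ is invertible.
\end{enumerate}
Conjecture (A) is a strong form of the Brian\c con--Skoda theorem.

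Both conjectures hold in dimension two \cite{L94} and for finitely supported ideals \cite{L08}. Cutkosky \cite{Cu} proved (B), and with it (A), for rings essentially of finite type over a field of characteristic zero. Murayama's vanishing theorem \cite{Mur} extends this to excellent $\mathbb Q$-algebras. In positive and mixed characteristic there are analogues of (A) for test ideals \cite{HY,MS}, but to our knowledge the conjectures themselves have remained open.

Theorem~\ref{classification} settles both: an excellent regular local ring $D$ satisfies (A) if and only if it satisfies (B), if and only if $\dim D\le 3$ or $\mathbb Q\subseteq D$. The positive assertion is proved in Section~3. It is a short deduction from known theorems, chiefly that of Chatzistamatiou and R\"ulling \cite{CR}.

The main result is the negative assertion. Let $D$ be \emph{any} regular local ring of dimension $r\ge4$ whose residue field has characteristic $p>0$. Theorem~\ref{main} gives, for each $n\ge r-3$, an $\m$-primary ideal $I$ with
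\[
\adj(I^{n+1})\ne I\adj(I^n).
\]
Thus (A) cannot be repaired by replacing $\ell(I)-1$ with a bound that depends only on $D$.

In Section~6 we turn to the subadditivity property $\adj(IJ)\subseteq\adj(I)\adj(J)$. It is known for smooth complex varieties \cite{DEL}, in dimension two \cite{TW}, and for generalized monomial ideals \cite{HS}; the general question is discussed in \cite{HS}. Theorem~\ref{subadd} shows that it fails in every regular local ring of characteristic $p$ and dimension at least four.

The examples come from a plane curve in characteristic $p$, studied in Section~4. It has degree $pd+1$ and has $d^2$ cusps, which lie on a complete intersection. Its degree times its log canonical threshold is about $2d-d/(p+1)$, whereas by the Cayley--Bacharach theorem a form separating one cusp from the others has degree at least $2d-2$. We exploit this gap. The use of inseparability to defeat vanishing theorems goes back to Raynaud \cite{Ra}; for rational surfaces see Cascini and Tanaka \cite{CT}. Trading a fractional exponent for a power of an extra variable is suggested by Musta\c t\u a's summation formula \cite{Mus}. The proofs of Theorems~\ref{main} and~\ref{subadd} use only valuations and explicit blowups.

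\section{Preliminaries}

Throughout, $D$ is a regular local ring with maximal ideal $\m$ and residue field $k$. A \emph{projective model} over $D$ is the blowup of a nonzero ideal, and a \emph{spot} is a localization of a finitely generated algebra. General references are \cite{L94} and \cite[Chapter 18]{SH}.

\begin{definition}
Let $V$ be a valuation overring of $D$ with center $\p\ne0$.
\begin{enumerate}
\item[(1)] $V$, or its valuation $v$, is a \emph{prime divisor} of $D$ if its residue field has transcendence degree $\operatorname{ht}\p-1$ over that of $D_\p$. By Abhyankar \cite[Proposition 3]{Ab}, $V$ is then the order valuation ring of the last term in a finite sequence of local quadratic transforms of $D_\p$.
\item[(2)] For a regular local overring $S$ that is a spot over $D$, the \emph{Jacobian ideal} $J_{S/D}$ is the zeroth Fitting ideal of $\Omega_{S/D}$. These ideals are principal. On a nonsingular projective model $Y$ they form the sheaf $\omega_Y^{-1}$.
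\item[(3)] The \emph{log discrepancy} of a prime divisor $v$ with value group $\mathbb Z$ is $A_D(v)=1+v(J_{V/D})$. We also allow positive rational multiples of $v$, and scale $A_D(v)$ accordingly.
\item[(4)] The \emph{adjoint} of a nonzero ideal $I$ is
\[
\adj(I)=\{g\in D : v(g)+A_D(v)>v(I)\text{ for every prime divisor $v$ of $D$}\}.
\]
\end{enumerate}
\end{definition}

We use the following standard properties; see \cite[\S1]{L94} and \cite{HS}.

\begin{facts}\label{facts}
Let $s_1,\dots,s_r$ be a regular system of parameters of $D$.
\begin{enumerate}
\item[(1)] Let $S$ be a regular local overring that is a spot over $D$, and let $v$ be a prime divisor of $D$ dominating $S$. Then $v$ is a prime divisor of $S$, and $A_D(v)=A_S(v)+v(J_{S/D})$. If $S$ lies on the blowup of $(s_1,\dots,s_h)$ and $(s_1,\dots,s_h)S=eS$, then $J_{S/D}=e^{h-1}S$.
\item[(2)] If $v$ is a prime divisor dominating $D$, then $A_D(v)\ge\sum v(s_a)$.\footnote{Use induction on the length of the quadratic sequence along $v$. The order valuation gives equality. Otherwise let $S$ be the first quadratic transform and let $s_1$ have least value. Then $s_1$ and the nonunits among the $s_a/s_1$ are part of a regular system of parameters of $S$, and (1) applies.}
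\item[(3)] Assigning positive rational values to the $s_a$ defines a \emph{monomial valuation} $v$. It is a prime divisor with $A_D(v)=\sum v(s_a)$. Its valuation ideals are generated by monomials, and its associated graded ring is the polynomial ring over $k$ in the initial forms of the $s_a$.
\item[(4)] If $Y$ is a nonsingular projective model on which $I$ is invertible, then $\adj(I)=H^0(Y,I\omega_Y)$.
\end{enumerate}
\end{facts}

\section{Nonsingular projective models over $D$}

The passage from (B) to (A) is due to Lipman \cite[\S2]{L94}. We need it in the following form.

\begin{proposition}\label{koszul}
Let $Y$ be a nonsingular projective model over $D$ on which $I$ is invertible, let $\ell=\ell(I)$, and let $n\ge\ell-1$. If $H^i(Y,I^{n-i}\omega_Y)=0$ for $1\le i\le \ell-1$, then $\adj(I^{n+1})=I\adj(I^n)$.
\end{proposition}

\begin{proof}
By Facts~\ref{facts}.4, the hypothesis and the conclusion are unaffected by the faithfully flat extension $D\to D[T]_{\m D[T]}$. So we may assume that $I$ has a reduction with $\ell$ generators. These generate $I\OO_Y$, and their Koszul complex gives an exact sequence
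\[
0\to I^{n+1-\ell}\omega_Y\to\cdots\to (I^{n-1}\omega_Y)^{\binom{\ell}{2}}\to (I^n\omega_Y)^{\ell}\to I^{n+1}\omega_Y\to0 .
\]
The hypothesis makes the last map surjective on global sections.
\end{proof}

\begin{theorem}\label{positive}
Assume that $D$ is excellent, and that $\dim D\le3$ or $\mathbb Q\subseteq D$. Let $I$ be a nonzero ideal. Then $H^i(Y,I\omega_Y)=0$ for $i>0$ and every nonsingular projective model $Y$ on which $I$ is invertible. Moreover, {\rm(A)} holds for $I$.
\end{theorem}

\begin{proof}
Such a model $Y$ exists by \cite{Hi} if $\mathbb Q\subseteq D$, and by \cite[\S4]{CP} if $\dim D\le3$. By Proposition~\ref{koszul} it suffices to prove the vanishing for all $I$, including $I=D$. If $\mathbb Q\subseteq D$, this is a case of \cite[Theorem A]{Mur}, since $I\OO_Y$ is globally generated and $Y\to\Spec D$ is birational.

Assume $\dim D\le3$. The higher direct images of the structure sheaf vanish for a projective birational morphism of excellent regular schemes \cite{CR}. By duality, $H^i(Y,\omega_Y)=0$ for $i>0$. This settles the case of a principal ideal. After removing a principal factor, we may therefore assume that $I=(b_1,\dots,b_h)$ is a proper ideal of height at least two.

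Let $D'=D[T_1,\dots,T_h]_{\m D[T]}$ and $Y'=Y\times_DD'$. The element $b=\sum T_ab_a$ is prime in $D'$. Let $Z\subset Y'$ be its zero scheme as a section of $I\OO_{Y'}$. Then $Z$ is obtained by localization from the total space of the vector bundle $\ker(\OO_Y^h\to I\OO_Y)$. Hence $Z$ is regular and integral, and it is proper and birational over the excellent domain $D'/bD'$, which has dimension at most two. Lipman's vanishing theorem for surfaces (\cite[Theorem 2.3]{L78}, \cite[Theorem 10.4]{Ko}) gives $H^i(Z,\omega_Z)=0$ for $i>0$. The exact sequence
\[
0\to\omega_{Y'}\to I\omega_{Y'}\to\omega_Z\to0
\]
shows that $H^i(Y',I\omega_{Y'})=0$ for $i>0$. Faithful flatness completes the proof.
\end{proof}

\section{A cuspidal plane curve}

The following notation is in force for the rest of the article, except in Theorem~\ref{classification}. The ring $D$ need not be excellent.

\begin{notation}\label{not}
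\begin{enumerate}
\item[]
\item[(1)] $D$ has dimension $r\ge4$, and $k$ has characteristic $p>0$. We fix regular parameters $x,y,z,w,t_1,\dots,t_{r-4}$ and put $\n=(x,y,z)D$. We write $t$ for the list of the $t_a$, which is empty if $r=4$.
\item[(2)] $Y_0$ is the blowup of $\n$, and $W\cong\mathbb P^2_k$ is its closed fiber. If $S$ is the local ring of $Y_0$ at a point of $W$, we choose $e\in\{x,y,z\}$ with $\n S=eS$, taking $e=z$ when possible. Then $e,w,t$ are part of a regular system of parameters of $S$, and they generate the ideal $\m S$ of $W$. For a form $H$ in $x,y,z$ we put $\tilde H=H/e^{\deg H}\in S$.
\item[(3)] $d\ge2$ is an integer with $d\equiv-1\pmod p$. We define forms with integer coefficients by
\[
B=x^d-z^d,\qquad P=y^d-z^d,\qquad f=zP^p-xB^p,
\]
\[
G=\frac{B}{x-z}\cdot\frac{P}{y-z},\qquad F=f^6G .
\]
Thus $\deg G=2d-2$ and $\deg F=(6p+2)d+4$.
\item[(4)] $\Gamma\subset W$ is the finite scheme $B=P=0$. It is reduced and contains $o=(1:1:1)$, and $x$ and $z$ do not vanish on it. For $q\in\Gamma$, let $S_q$ be the local ring of $Y_0$ at $q$. Then $z,w,t$ together with
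\[
\alpha=\tilde P-\tilde x^{(d+1)/p}\tilde B,\qquad \beta=\tilde B
\]
form a regular system of parameters of $S_q$.
\item[(5)] $\lambda=\dfrac1p+\dfrac1{p+1}<1$ and $\theta=6p(p+1)+p$.
\end{enumerate}
\end{notation}

\begin{lemma}\label{curve}
Assume Notation~\ref{not}.
\begin{enumerate}
\item[(1)] The curve $f=0$ in $W$ is smooth away from $\Gamma$. For $q\in\Gamma$ we have $\tilde f\equiv\alpha^p+\tilde x\beta^{p+1}\pmod{pS_q}$.
\item[(2)] $G$ vanishes on $\Gamma\setminus\{o\}$, and $G(o)\ne0$.
\item[(3)] A form over $k$ of degree $2d-3$ that vanishes on $\Gamma\setminus\{o\}$ also vanishes at $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the chart $z=1$ of $W$ we have $\partial f/\partial x=-B^p$, so a singular point satisfies $B=P=0$. The only point of the curve with $z=0$ is $(0:1:0)$, and $\partial f/\partial z\ne0$ there. Modulo $p$,
\[
\tilde f=\tilde P^p-\tilde x\tilde B^p\equiv\alpha^p+(\tilde x^{d+1}-\tilde x)\tilde B^p=\alpha^p+\tilde x\beta^{p+1}.
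\]
This proves item 1. Item 2 is clear, with $G(o)=d^2$.

For item 3, we may take $k$ algebraically closed and set $z=1$. Reducing a polynomial modulo $x^d-1$ and $y^d-1$ does not raise its degree or change its values on $\Gamma$. The remainder has degree less than $d$ in each variable, so it is determined by these values. The remainder of the given form is therefore a scalar multiple of $G$. Since $G$ has degree $2d-2$, the scalar is zero.
\end{proof}

The next lemma expresses the fact that the log canonical threshold of the cusps is $\lambda$, in a form valid in mixed characteristic.

\begin{lemma}\label{lct}
Let $v$ be a prime divisor dominating $D$, and let $S$ be the local ring on $Y_0$ dominated by $v$. There is $f^*\in S$ with $f^*\equiv\tilde f\pmod{pS}$ such that
\[
A_D(v)\ \ge\ 3v(e)+v(w)+\sum v(t_a)+\lambda v(f^*).
\]
\end{lemma}

\begin{proof}
Put $\sigma=v(e)+v(w)+\sum v(t_a)$. Since $A_D(v)=A_S(v)+2v(e)$, we must show that $A_S(v)\ge\sigma+\lambda v(f^*)$.

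If the center of $v$ is not in $\Gamma$, take $f^*=\tilde f$. By Lemma~\ref{curve}.1, either $f^*$ is a unit or $e,w,t,f^*$ are part of a regular system of parameters of $S$. In both cases Facts~\ref{facts}.2 applies.

Suppose $S=S_q$ with $q\in\Gamma$, and take $f^*=\alpha^p+\tilde x\beta^{p+1}$. If $pv(\alpha)\ne(p+1)v(\beta)$, then $v(f^*)$ is the smaller of these two numbers. Hence $\lambda v(f^*)\le v(\alpha)+v(\beta)$, and Facts~\ref{facts}.2 applies again.

If $pv(\alpha)=(p+1)v(\beta)$, put $\gamma=\alpha/\beta$ and $\eta=\beta/\gamma^p$. Then $v(\gamma)>0$, $v(\eta)=0$, and
\[
f^*=\gamma^{p(p+1)}\eta^p(1+\tilde x\eta).
\]
Let $S'$ be the localization of $S[\gamma,\eta]$ at the center of $v$. It is reached by blowing up, in turn,
\[
(\alpha,\beta),\quad(\beta,\gamma),\quad(\beta/\gamma,\gamma),\quad\dots,\quad(\beta/\gamma^{p-1},\gamma).
\]
So $S'$ is regular and $J_{S'/S}=\beta\gamma^pS'=\gamma^{2p}S'$. The ring $S'/(z,w,t,\gamma)$ is a localization of the polynomial ring in $\eta$ over the residue field of $q$. Hence $1+\tilde x\eta$ is either a unit or completes $z,w,t,\gamma$ to a regular system of parameters of $S'$. It follows that
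\[
A_S(v)\ge\sigma+(2p+1)v(\gamma)+v(1+\tilde x\eta)\ge\sigma+\lambda v(f^*),
\]
because $\lambda p(p+1)=2p+1$ and $\lambda<1$.
\end{proof}

The factor $G$ makes $F$ slightly more singular at the points of $\Gamma\setminus\{o\}$ than at $o$. We choose an exponent $c$ that detects the difference.

\begin{lemma}\label{numbers}
There are positive integers $j,m$, depending only on $p$, such that $\gcd(j,2pm)=1$ and the number $c=j/m$ satisfies
\begin{equation}\label{c}
\frac{2p+1}{\theta}+\frac1m\ \le\ c\ \le\ \frac\lambda6 .
\end{equation}
For such integers, $(6p+2)c<2$.
\end{lemma}

\begin{proof}
The inequalities say that
\[
\frac{j(\theta-p)}{2p+1}\le m\le\frac{(j-1)\theta}{2p+1}.
\]
The length of this interval tends to infinity with $j$. Take $j$ to be a large prime, and take $m$ in the interval and not divisible by $j$. Finally,
\[
(6p+2)\frac{\lambda}{6}=\frac{6p^2+5p+1}{3p^2+3p}<2.\qedhere
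\]
\end{proof}

We fix such $j$, $m$ and $c$ from now on.

\section{Adjoints of powers}

\begin{construction}\label{constr}
Let $n\ge r-3$ and put $s=n-r+4\ge1$. Since $\gcd(j,2pm)=1$, there are arbitrarily large $d$ with $d\equiv-1\pmod p$ and $m(2d-s)\equiv1\pmod j$. For such $d$, define the integer $L$ by
\begin{equation}\label{L}
2d-s-c(L-1)=\frac1m .
\end{equation}
As a function of $d$, the number $L$ has slope $2/c>6p+2$. We take $d$ so large that $L\ge\deg F$ and $L>m+1$. Define
\[
\fb=F\n^{L-\deg F}+\m\n^L,\qquad I=\fb+w^m\n+(w^{m+1},t)D,
\]
\[
N=m(s+1)-j-1,\qquad g=Gw^N .
\]
The ideal $I$ is $\m$-primary, so $\ell(I)=r$. Note that $N\ge m$.
\end{construction}

\begin{theorem}\label{main}
Let $D$ be a regular local ring of dimension $r\ge4$ whose residue field has positive characteristic, and let $n\ge r-3$. With $I$ and $g$ as in Construction~\ref{constr},
\[
g\in\adj(I^{n+1})\qquad\text{and}\qquad g\notin I\adj(I^n).
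\]
\end{theorem}

\begin{proof}
\emph{Step 1: $g\in\adj(I^{n+1})$.}
Let $v$ be a prime divisor of $D$. If $v$ does not dominate $D$, then $v(I)=0$ and there is nothing to prove. Otherwise let $S$ and $f^*$ be as in Lemma~\ref{lct}, and put $\varphi=\min\{v(\tilde f),v(\m)\}$. Since $p\in\m$, we have $v(f^*)\ge\varphi$. Hence
\begin{equation}\label{lower}
v(g)+A_D(v)\ge(2d+1)v(e)+(N+1)v(w)+\sum v(t_a)+v(\tilde G)+\lambda\varphi .
\end{equation}
On the other hand,
\[
v(\fb)=Lv(e)+\min\{v(\tilde F),v(\m)\}\le Lv(e)+6\varphi+v(\tilde G).
\]
Write $n+1=(r-4)+(s+1-c)+c$. The number $v(I)$ is at most each of $v(t_a)$, $v(w^m\n)$ and $v(\fb)$, so
\begin{equation}\label{upper}
\begin{split}
(n+1)v(I)\le{}&\sum v(t_a)+(s+1-c)\bigl(mv(w)+v(e)\bigr)\\
&+c\bigl(Lv(e)+6\varphi+v(\tilde G)\bigr).
\end{split}
\end{equation}
We have $m(s+1-c)=N+1$, $6c\le\lambda$ and $c<1$. Subtracting (\ref{upper}) from (\ref{lower}) and using (\ref{L}) gives
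\[
v(g)+A_D(v)-(n+1)v(I)\ge\bigl(2d-s-c(L-1)\bigr)v(e)=\frac{v(e)}m>0 .
\]

\emph{Step 2: a lower bound on $\adj(I^n)$.}
Let $\nu$ be the monomial valuation on $D$ with
\[
\nu(x)=\nu(y)=\nu(z)=1,\qquad \nu(w)=\frac{L-1}m>1,\qquad \nu(t_a)=L.
\]
The natural generators of $F\n^{L-\deg F}$, $w^m\n$ and $(t)$ have value $L$. Those of $\m\n^L$ and $(w^{m+1})$ have larger value. Thus $\nu(I)=L$. By Facts~\ref{facts}.3 and (\ref{L}),
\begin{align*}
\nu(g)+A_D(\nu)&=2d+1+(s+1-c)(L-1)+(r-4)L\\
&=(n+1)L+\frac1m .
\end{align*}
All values of $\nu$ lie in $\frac1m\mathbb Z$. Therefore every $h\in\adj(I^n)$ satisfies
\[
\nu(h)\ge\nu(g)-L=\nu(\mu),\qquad\text{where }\mu=z^{2d-3}w^{N-m}.
\]
Consider the class of $h$ in degree $\nu(\mu)$ of the graded ring $k[x,y,z,w,t]$ of $\nu$. Set $t=0$ in this class, and let $H_h$ be the coefficient of $w^{N-m}$. Then $H_h\in k[x,y,z]$ is a form of degree $2d-3$, possibly zero.

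\emph{Step 3: $H_h(o)=0$ for every $h\in\adj(I^n)$.}
By Lemma~\ref{curve}.3 it suffices to show that $H_h(q)=0$ for $q\in\Gamma\setminus\{o\}$. Let $v$ be the monomial valuation on $S_q$ with
\[
v(z)=1,\quad v(w)=\frac Lm,\quad v(t_a)=L+1,\quad v(\alpha)=\frac{p+1}\theta,\quad v(\beta)=\frac p\theta .
\]
Then $v(\m)=1$. Lemma~\ref{curve} gives $v(\tilde f)\ge p(p+1)/\theta$ and $v(\tilde G)\ge p/\theta$, so $v(\tilde F)\ge1$. Inspection of the generators of $I$ now shows that $v(I)\ge L+1$. Also
\[
A_D(v)=3+\frac Lm+(r-4)(L+1)+\frac{2p+1}\theta .
\]
Using $N-m+1=m(s-c)$, and then (\ref{L}) and (\ref{c}), we obtain
\begin{align*}
v(\mu)+A_D(v)-n(L+1)&=2d-s-cL+\frac{2p+1}\theta\\
&=\frac1m-c+\frac{2p+1}\theta\ \le\ 0 .
\end{align*}
Since $h\in\adj(I^n)$, it follows that $v(h)>v(\mu)$. A monomial in the parameters of $S_q$ whose value exceeds $v(\mu)$ does not divide $\mu$. Hence $h$ belongs to
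\[
\q=(z^{2d-2},\,w^{N-m+1},\,t,\,\alpha,\,\beta)S_q .
\]

By Step 2, $h$ is a $D$-linear combination of monomials in $x,y,z,w,t$ of $\nu$-value at least $\nu(\mu)$. Since $\n S_q=zS_q$, each such monomial lies in $\q$, unless it is $w^{N-m}$ times a monomial of degree $2d-3$ in $x,y,z$. Therefore $h\equiv u\mu\pmod\q$, where the residue of $u\in S_q$ is the value of $H_h/z^{2d-3}$ at $q$. But $\mu\notin\q$, because $z,w,t,\alpha,\beta$ are regular parameters. So $u$ is not a unit, and $H_h(q)=0$.

\emph{Step 4: $g\notin I\adj(I^n)$.}
Suppose that $g$ is a linear combination of the generators of $I$ with coefficients in $\adj(I^n)$. Let $h_1,h_2,h_3$ be the coefficients of $w^mx$, $w^my$, $w^mz$. By Step 2, every term has $\nu$-value at least $\nu(g)$, and only generators of value $L$ contribute in degree $\nu(g)$. Pass to this degree in the graded ring, set $t=0$, and compare coefficients of $w^N$. The result is
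\[
G\equiv xH_{h_1}+yH_{h_2}+zH_{h_3}\pmod F\qquad\text{in }k[x,y,z].
\]
The forms $F$ and $H_{h_a}$ vanish at $o$, and $G$ does not. This contradiction completes the proof.
\end{proof}

\begin{example}
Let $D$ be $\mathbb F_2[[x,y,z,w]]$, or $\mathbb Z_2[[x,y,z]]$ with $w=2$. For $n=3$ we may take
\[
j=21,\qquad m=152,\qquad d=73,\qquad L=1036 .
\]
Then $\deg F=1026$ and $I=F\n^{10}+\m\n^{1036}+w^{152}\n+w^{153}D$. The element $Gw^{586}$ is in $\adj(I^4)$ and is not in $I\adj(I^3)$.
\end{example}

To disprove (B) we need a nonsingular model on which $I$ is invertible. No general theorem provides one in dimension four, so we construct it.

\begin{lemma}\label{model}
The ideal $I$ of Construction~\ref{constr} becomes invertible after finitely many blowups with nonsingular centers.
\end{lemma}

\begin{proof}
On $Y_0$, the divisors $e=0$, $w=0$ and $t_a=0$ have simple normal crossings, and their intersection is $W$. We call their union, and later its reduced total transforms, the \emph{boundary}. Locally $\fb\OO_{Y_0}=e^L\fc$, where $\fc=(\tilde F,e,w,t)$ is the ideal in $Y_0$ of the divisor $C=\{F=0\}$ on $W$. The other generators of $I\OO_{Y_0}$ are monomials in the boundary.

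Blow up a closed point or a regular curve contained in $C$. Let $E$ be the exceptional divisor and $W'$ the strict transform of $W$. On the standard charts one sees that $\fc$ extends to $\OO(-E)\fc'$, where $\fc'$ is the ideal of an effective divisor $C'$ on $W'$. This divisor is the pullback of $C$ minus $E|_{W'}$. The strict transforms of the original boundary divisors still cut out $W'$, so the process can be repeated.

First blow up closed points until the support of $C'$, together with the exceptional curves, has simple normal crossings on $W'$. This is possible by embedded resolution of curves on a surface. Then blow up components of $C'$ one at a time. Each of these blowups leaves $W'$ unchanged and lowers one coefficient of $C'$ by one. All the centers have normal crossings with the boundary. After finitely many steps $C'=0$.

At this stage $I$ extends to a sum of ideals of divisors supported on a boundary with simple normal crossings. Such an ideal is made invertible by repeatedly blowing up the intersection of two boundary components. Goward's algorithm \cite{Go} does this; it is combinatorial and applies on any regular scheme.
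\end{proof}

\begin{corollary}\label{B}
Conjecture {\rm(B)} fails for an $\m$-primary ideal in every regular local ring of dimension at least four whose residue field has positive characteristic.
\end{corollary}

\begin{proof}
Take $n=r$ in Theorem~\ref{main}, and let $Y$ be the model given by Lemma~\ref{model}. By Proposition~\ref{koszul}, $H^i(Y,I^{r-i}\omega_Y)\ne0$ for some $i$ with $1\le i\le r-1$. So (B) fails for $I^{r-i}$.
\end{proof}

\begin{theorem}\label{classification}
The following are equivalent for an excellent regular local ring $D$.
\begin{enumerate}
\item[(1)] Conjecture {\rm(A)} holds for every nonzero ideal of $D$.
\item[(2)] There is an integer $n_0$ such that $\adj(I^{n+1})=I\adj(I^n)$ for all $n\ge n_0$ and all $\m$-primary ideals $I$.
\item[(3)] Conjecture {\rm(B)} holds for every nonzero ideal of $D$.
\item[(4)] $\dim D\le3$ or $\mathbb Q\subseteq D$.
\end{enumerate}
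\end{theorem}

\begin{proof}
Item 4 implies items 1 and 3 by Theorem~\ref{positive}. Item 1 implies item 2 because $\ell(I)\le\dim D$. If item 4 fails, then $\dim D\ge4$ and $k$ has positive characteristic. In that case item 2 fails by Theorem~\ref{main}, and item 3 fails by Corollary~\ref{B}.
\end{proof}

\section{Adjoints of products}

\begin{theorem}\label{subadd}
Let $D$ be a regular local ring of characteristic $p>0$ and dimension $r\ge4$. Then there is an $\m$-primary ideal $\fa$ such that
\[
\adj(\fa\n^3)\not\subseteq\adj(\fa)\adj(\n^3).
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{numbers} we can choose $d\ge3$ in Notation~\ref{not} so that $2d-2>c\deg F$. By (\ref{c}) we have $c\theta>2p+1$. Choose a rational number $\varepsilon$ and an integer $M$ with
\[
0<\varepsilon\le\frac\theta m,\qquad (2d+r-4)\varepsilon\le c\theta-(2p+1),\qquad M\varepsilon\ge\theta .
\]
Put
\[
\fa=(F,w^m)D+\m^M,\qquad N=m-j-1,\qquad g=Gw^N .
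\]

We first show that $g\in\adj(\fa\n^3)$. If a prime divisor $v$ does not dominate $D$, then $v(\fa\n^3)=v(\n^3)\le v(g)$. If $v$ dominates $D$, then Lemma~\ref{lct} holds with $f^*=\tilde f$, since $p=0$ in $D$. Thus
\begin{align*}
v(g)+A_D(v)&\ge(2d+1)v(e)+(N+1)v(w)+v(\tilde G)+\lambda v(\tilde f),\\
v(\fa\n^3)&\le cv(F)+(1-c)mv(w)+3v(e)\\
&=(c\deg F+3)v(e)+(N+1)v(w)+cv(\tilde G)+6cv(\tilde f).
\end{align*}
The difference is at least $(2d-2-c\deg F)v(e)>0$, as required.

The order valuation of $D_\n$ has log discrepancy $3$, so $\adj(\n^3)\subseteq\n$. It remains to show that $g\notin\n\adj(\fa)$. Choose a coefficient field, so that $\widehat D=k[[x,y,z,w,t]]$. For $h\in D$, set $t=0$ and let $H_h$ be the component of degree $2d-3$ of the coefficient of $w^N$.

Let $h\in\adj(\fa)$ and $q\in\Gamma\setminus\{o\}$. Let $v$ be the monomial valuation on $S_q$ with
\[
v(z)=v(t_a)=\varepsilon,\qquad v(w)=\theta/m,\qquad v(\alpha)=p+1,\qquad v(\beta)=p .
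\]
Since $D$ contains $\mathbb F_p$, we have $\tilde f=\alpha^p+\tilde x\beta^{p+1}$ and $\tilde G\in(\alpha,\beta)S_q$. Hence $v(F)\ge\theta$, and so $v(\fa)\ge\theta$. For $\mu=z^{2d-3}w^N$ we have
\[
v(\mu)+A_D(v)=(2d+r-4)\varepsilon+(1-c)\theta+2p+1\le\theta .
\]
Therefore $v(h)>v(\mu)$, and $h\in(z^{2d-2},w^{N+1},t,\alpha,\beta)S_q$.

Write $q=(x_0:y_0:1)$ over its residue field $k(q)$. The substitution $x\mapsto x_0z$, $y\mapsto y_0z$ induces a local homomorphism $S_q\to k(q)[[z,w,t]]$ that kills $\alpha$ and $\beta$. The coefficient of $\mu$ in the image of $h$ is $H_h(x_0,y_0,1)$, and by the last paragraph it is zero. Lemma~\ref{curve}.3 now gives $H_h(o)=0$.

If $g=xh_1+yh_2+zh_3$ with $h_a\in\adj(\fa)$, then $G=xH_{h_1}+yH_{h_2}+zH_{h_3}$. This contradicts $G(o)\ne0$.
\end{proof}

\begin{remark}
Unlike Theorem~\ref{classification}, Theorem~\ref{subadd} is not a full classification. We do not decide subadditivity in dimension three or in mixed characteristic.
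\end{remark}

\end{document}
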